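\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage[letterpaper,margin=0.9in]{geometry}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Bub}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\one}{\mathbf 1}

\title[The quantum Ising model beyond $\mathbb Z^d$]{Gap, order, and an essential singularity for the quantum Ising model beyond $\mathbb Z^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider the ground state of the transverse-field Ising model with free boundary conditions on an infinite transitive graph, such as a hyperbolic lattice or a regular tree. When the graph is nonamenable, the usual sharpness arguments do not locate the onset of order in this state. We prove that there is always a single coupling $J_u$ below which the Hamiltonian is uniformly gapped and above which the ground state has long-range order. We then determine the nature of this transition on Cayley trees, where recent numerical studies disagree. The coupling $J_u$ is strictly larger than the critical coupling of the Bethe lattice, and the bulk order parameter jumps there. The boundary magnetization, on the other hand, vanishes as $\exp[-(J-J_u)^{-1/2+o(1)}]$, and so has no finite critical exponent. The gap closes as $(J_u-J)^{1/2+o(1)}$.
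\end{abstract}

\maketitle

\section{Introduction}

Let $\Lambda$ be a finite graph, and place at each vertex $x$ a copy of $\mathbb C^2$ with Pauli matrices $X_x$ and $Z_x$. The \textbf{quantum Ising model} with coupling $J\geq0$, transverse field $h>0$, and longitudinal fields $\eta_x\geq 0$ has Hamiltonian
\[
H=-J\sum_{\{x,y\}\in E(\Lambda)}Z_xZ_y-h\sum_xX_x-\sum_x\eta_xZ_x .
\]
We take $h=1$ and $\eta=0$ unless we say otherwise, and the word \emph{field} will refer to $\eta$. By the Perron--Frobenius theorem there is a unique ground state $\psi$, which is positive in the basis diagonalizing the $Z_x$. We write $E_0$ for its energy, $\av{\cdot}_\Lambda$ for expectations in it, and $\Delta_\Lambda(J)$ for the \textbf{spectral gap} above it.

Now let $G$ be an infinite, connected, vertex-transitive graph of finite degree $D$. Write $B(x,n)$ for the ball of radius $n$ around $x$, fix a root $o$, and put $B_n=B(o,n)$. Letting $\Lambda$ range over finite subgraphs of $G$, we define
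\[
\Delta(J):=\inf_\Lambda\Delta_\Lambda(J)\qquad\text{and}\qquad q(J):=\inf_{x,y\in G}\,\sup_\Lambda\av{Z_xZ_y}_\Lambda .
\]
The infimum and supremum over $\Lambda$ are monotone limits along any exhaustion of $G$. We call the model \textbf{gapped} if $\Delta(J)>0$, and say that it has \textbf{long-range order} if $q(J)>0$.

A basic question is whether anything lies between these two regimes. On $\mathbb Z$, Pfeuty's exact solution \cite{Pf} shows that they meet at $J=1$. On $\mathbb Z^d$, sharpness of the transition was proven by Bj\"ornberg and Grimmett \cite{BG}, extending the classical theorem of Aizenman, Barsky, and Fern\'andez \cite{ABF}. What these arguments identify is the point at which a weak field, applied at a positive proportion of the vertices, begins to magnetize the bulk. On a nonamenable graph the free state need not notice this point at all. Newman and Wu \cite{NW} found an intermediate phase of this kind for the classical Ising model on the product of a tree with $\mathbb Z$, in suitable ranges of the parameters. Its counterpart in percolation is the phase $p_c<p<p_u$ with infinitely many infinite clusters, which was recently shown to exist on every nonamenable transitive graph \cite{OAI}. This paper concerns the second transition of the quantum model, at which the free state orders.

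\medskip

\textbf{Gap or order.} Our first result rules out a gapless disordered phase on every transitive graph.

\begin{theorem}[Sharpness]\label{thm:sharp}
Let $G$ be an infinite, connected, transitive graph of degree $D<\infty$. There exists $J_u\in[1/D,1]$ with the following properties.
\begin{enumerate}
\item If $J<J_u$ then $0<\Delta(J)\leq2\sqrt{D(J_u-J)}$ and $q(J)=0$.
\item If $J>J_u$ then $\Delta(J)=0$ and $q(J)\geq\frac1{294}\min\{J-J_u,1\}$.
\item We have $\Delta(J_u)=0$. If $G$ has exponential growth then also $q(J_u)=0$.
\end{enumerate}
\end{theorem}

The model turns out to be gapped exactly when its two-point function is a bounded operator on $\ell^2$. Theorem~\ref{thm:sharp} therefore corresponds to the equality of $p_u$ with the operator threshold $p_{2\to2}$ of Hutchcroft \cite{H19}. The closest precedent is due to Hutchcroft and Pan \cite{HP}, who proved this equality for percolation on the product of a tree with an infinite amenable Cayley graph and on the lamplighter graph over a tree. No such equality holds for classical models on arbitrary transitive graphs. For example, the free classical Ising model on the $(b+1)$-regular tree has two-point function $(\tanh\beta)^{d(x,y)}$, which is unbounded on $\ell^2$ once $\tanh\beta\geq b^{-1/2}$ but always decays to zero.

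\medskip

\textbf{The Cayley tree.} Let $G=T$ be the $(b+1)$-regular tree with $b\geq2$, whose balls $B_n$ are known as Cayley trees. Let $\av{\cdot}_{n,\eta}$ be the ground state on $B_n$ with field $\eta$ at every leaf, and let $z_n$ be a leaf. The critical coupling of the \textbf{Bethe lattice} is
\[
J_c:=\inf\Bigl\{J:\lim_{\eta\downarrow0}\liminf_{n\to\infty}\av{Z_o}_{n,\eta}>0\Bigr\}.
\]
We define the \textbf{boundary magnetization} and the \textbf{magnetization per site} by
\[
m_\partial(J):=\lim_{\eta\downarrow0}\limsup_{n\to\infty}\av{Z_{z_n}}_{n,\eta},
\qquad
m(J):=\limsup_{n\to\infty}\Bigl\langle\Bigl(\frac1{|B_n|}\sum_{x\in B_n}Z_x\Bigr)^2\Bigr\rangle_{B_n}^{1/2}.
\]

What is known about these quantities is numerical. For $b=2$, Nagaj, Farhi, Goldstone, Shor, and Sylvester \cite{NFGSS} located the transition at $J_c$. Wang, Nussinov, and Ortiz \cite{WNO} find $J_c\approx0.448$ and a second transition at $J\approx0.535$, where the bulk order parameter jumps and the boundary begins, very slowly, to polarize. Richelli and Chepiga \cite{RC} instead place the onset of boundary magnetization at $J\approx1/1.76\approx0.568$. They fit a power law with exponent about $1.32$ and propose a universality class with exponents of this kind. The next two theorems confirm the two transitions and the jump for every $b$. They also show that the boundary orders at the same point as the free bulk, and that $m_\partial$ obeys no power law.

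\begin{theorem}[Two transitions]\label{thm:jump}
On $T$ we have $J_c<J_u$ and $q(J_u)=0<\inf_{J>J_u}q(J)$.
\end{theorem}

\begin{theorem}[Essential singularity]\label{thm:essential}
On $T$, both $m_\partial$ and $m$ vanish on $[0,J_u]$. There are positive constants $c$ and $C$, depending only on $b$, such that
\[
\exp\bigl[-C\eps^{-1/2}\log^{5/2}(1/\eps)\bigr]\leq m_\partial(J_u+\eps),\ m(J_u+\eps)\leq\exp\bigl[-c\eps^{-1/2}\bigr]
\]
for all sufficiently small $\eps>0$. The same holds with $\liminf$ in place of $\limsup$ in the definitions.
\end{theorem}

Thus the magnetization has a transition of infinite order. A singularity of the same form occurs for the giant component of the uniformly grown random graph \cite{BJR}. Here it arises because order sets in only at distance $\eps^{-1/2+o(1)}$ from the leaves, and the proportion of vertices that far from the leaves is exponentially small in this distance. We also find the rate at which the gap closes.

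\begin{theorem}[The gap]\label{thm:gap}
On $T$, there are positive constants $c$ and $C$ depending only on $b$ such that
\[
\frac{c\sqrt\eps}{\log^{9/2}(1/\eps)}\leq\Delta(J_u-\eps)\leq C\sqrt\eps
\qquad\text{and}\qquad
\frac{c}{n\log^4n}\leq\Delta_{B_n}(J_u)\leq\frac{C\log n}{n}
\]
for all sufficiently small $\eps>0$ and all $n\geq2$.
\end{theorem}

\subsection{The susceptibility matrix}
For a finite graph $\Lambda$ at zero field, define the \textbf{two-point function} and the \textbf{susceptibility matrix} by
\[
\tau^\Lambda_t(x,y):=\bigl\langle Z_x\psi,e^{-|t|(H-E_0)}Z_y\psi\bigr\rangle,
\qquad
\chi_\Lambda(x,y):=\int_{\mathbb R}\tau^\Lambda_t(x,y)\,dt .
\]
We will compare the \textbf{norm}, the \textbf{local susceptibility}, and the \textbf{bubble diagram}
\[
\lambda_\Lambda:=\|\chi_\Lambda\|_{2\to2},\qquad
\ell_\Lambda:=\max_x\chi_\Lambda(x,x),\qquad
\Bub_\Lambda:=\max_x\sum_y\int_{\mathbb R}\tau^\Lambda_t(x,y)^2\,dt .
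\]
The main step towards Theorem~\ref{thm:sharp} is the following estimate, which needs no symmetry. It says that the gap can close only if, at a slightly larger coupling, some single spin responds strongly to a field applied to that spin alone.

\begin{theorem}[Local criterion]\label{thm:local}
Let $\Lambda$ be a finite connected graph with at least two vertices and degrees at most $D$. There is $C=C(D)$ such that if $1/(2D)\leq J<J+\eps\leq2$ then
\[
\frac{2}{\Delta_\Lambda(J)}\leq\lambda_\Lambda(J)\leq C\eps^{-2}\ell_\Lambda(J+\eps)^2 .
\]
\end{theorem}

The proof uses the Aizenman--Graham inequality \cite{AG}, which Bj\"ornberg \cite{Bj} applied to the quantum model on $\mathbb Z^d$ together with an infrared bound. No spatial infrared bound is available on a general graph. We show that the bound in the time direction given by the double commutator, familiar from \cite{DLS}, is enough.

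As in \cite{HP,HP2}, we link the operator threshold to the onset of order through a sharpness statement along a single fibre, which for us is the time line of one vertex. We prove this statement with the differential inequality of \cite{ABF}, and convert it into long-range order with a quantitative form of an argument of Lebowitz \cite{L77}. On the tree, the threshold is marked by the decay rate $b^{-1/2}$ along geodesics, the rate that appears for percolation in \cite{Sch,HP}. The lower bounds in Theorem~\ref{thm:gap} use a continuous-time version of the reflection inequality of Duminil-Copin and Panis \cite{DCP}.

\begin{remark}
We do not claim that the powers of the logarithm are optimal. For hyperbolic lattices we prove Theorem~\ref{thm:sharp} only: the proofs of Theorems~\ref{thm:jump}--\ref{thm:gap} use the tree structure.
\end{remark}

\section{Proof}

Throughout, $c$ and $C$ are positive constants depending only on $D$, and estimates involving them are asserted for couplings in $[1/(2D),2]$. Inequalities between matrices are entrywise, norms are $\ell^2$ norms, and $A$ is the adjacency matrix. We drop $\Lambda$ from the notation when it is fixed.

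\subsection{Correlation inequalities}
Write $H=V-h\sum_xX_x$. The matrix $e^{-\delta V/2}e^{\delta h\sum X_x}e^{-\delta V/2}$ is a multiple of the transfer matrix of a classical Ising ferromagnet on $\Lambda\times\delta\mathbb Z$. This ferromagnet has fields $\delta\eta_x$, coupling $\delta J$ on space bonds, and coupling $K=-\frac12\log\tanh(\delta h)$ on time bonds. The same matrix equals $e^{-\delta H_\delta}$, where $H_\delta$ is analytic in $(\delta,J,h,\eta)$ near $\delta=0$ and $H_0=H$. We let the extent in time tend to infinity and then let $\delta\downarrow0$. Since the ground state is simple, truncated correlations decay exponentially in time uniformly in small $\delta$, and all correlations converge together with their derivatives in the parameters. The limit is a stationary reversible process $\sigma(t)\in\{\pm1\}^\Lambda$ with
\[
\av{F(\sigma(0))F'(\sigma(t))}=\av{F\psi,e^{-|t|(H-E_0)}F'\psi}.
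\]

We recall the facts we need about finite classical ferromagnets with couplings $K_{uv}\geq0$ and non-negative fields, writing $\av{\cdot\,;\cdot}$ for covariance. By Griffiths' inequalities, products of spins have non-negative means and covariances, so their means increase with the couplings and fields. By the FKG inequality, increasing functions are positively correlated. By the GHS inequality, $\av{\sigma_u}$ is a concave function of a common multiplier of the fields. See \cite{FV,L74}. If $\av{\cdot}'$ has smaller fields than $\av\cdot$ and $F,F'$ are products of spins, then \cite{L77}
\begin{equation}\label{eq:L77}
\bigl|\av{F'}\av{FF'}'-\av{FF'}\av{F'}'\bigr|\leq\av F-\av F'.
\end{equation}
At zero field, abbreviate $\av{\sigma_u\sigma_v}$ to $\av{uv}$. The Simon--Lieb inequality, in the form given in \cite{DCT}, states that
\begin{equation}\label{eq:SLc}
\av{xz}\leq\sum_{v\in S,\,w\notin S}\tanh(K_{vw})\av{xv}_S\av{wz}\qquad(x\in S,\ z\notin S),
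\end{equation}
where $\av\cdot_S$ is the model on $S$ alone. The Aizenman--Graham inequality \cite{AG} states that
\begin{multline}\label{eq:AGc}
\av{xz}\av{yw}+\av{xw}\av{yz}\leq\av{\sigma_x\sigma_y;\sigma_z\sigma_w}
+\av{xy}\bigl(\av{xz}\av{xw}+\av{yz}\av{yw}\bigr)\\
+\sum_{(u,v)}\tanh(K_{uv})\av{\sigma_x\sigma_y;\sigma_u\sigma_v}\av{vz}\av{vw},
\end{multline}
where the sum is over ordered pairs and the four vertices need not be distinct.

Passing to the limit gives the following inequalities for the quantum model at zero field:
\begin{gather}
e^{-2|t|}\tau_0\leq\tau_t\leq\tau_0,\qquad \tau_{s+t}\leq\tau_s\tau_t\quad(s,t>0\text{ in the last inequality}),\label{eq:basic}\\
0\leq\partial_J\tau_t\leq\int_{\mathbb R}\tau_sA\tau_{t-s}\,ds,\label{eq:Leb}\\
\tau_t(x,z)\leq J\sum_{v\in S,\,w\notin S,\,v\sim w}\int_{\mathbb R}\tau^S_s(x,v)\tau_{t-s}(w,z)\,ds\qquad(x\in S,\ z\notin S).\label{eq:SL}
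\end{gather}
The three bounds in \eqref{eq:basic} are, in order, instances of the inequalities of Griffiths, of Messager and Miracle-Sol\'e \cite{MMS}, and of Simon \cite{Si}. The upper bound in \eqref{eq:Leb} is Lebowitz's four-point inequality \cite{L74}, and \eqref{eq:SL} comes from \eqref{eq:SLc}. Comparison with a single edge also gives $\tau_0(x,y)\geq c_0$ for neighbours $x,y$, where $c_0=c_0(D)>0$. For infinite graphs we define $\tau$ and $\chi$ as increasing limits, and \eqref{eq:basic} and \eqref{eq:SL} remain true.

Finally, $dK/dh=-\delta/\sinh(2\delta h)\to-1/(2h)$. Bounding $\tanh K_{uv}$ by $\delta J$ on space bonds and by $1$ on time bonds, we get for any product of spins $F$ that
\begin{equation}\label{eq:bonds}
\limsup_{\delta\downarrow0}\sum_{\{u,v\}}\tanh(K_{uv})\av{F;\sigma_u\sigma_v}\leq(J\partial_J-2h\partial_h)\av F,
\end{equation}
where the sum is over all space and time bonds.

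\subsection{The sum rule}
For real $f$ let $Z_f=\sum_xf(x)Z_x$, and let $\mu_f$ be the spectral measure of $H-E_0$ in the vector $Z_f\psi$. By spin-flip symmetry this vector is orthogonal to $\psi$, so $\mu_f$ is supported in $[\Delta,\infty)$. We have
\begin{equation}\label{eq:sumrule}
\av{f,\chi f}=\int\frac2E\,d\mu_f(E),\qquad
\int E\,d\mu_f(E)=\tfrac12\av{[Z_f,[H,Z_f]]}=2\sum_xf(x)^2\av{X_x}\leq2\|f\|^2 .
\end{equation}
By Cauchy--Schwarz,
\begin{equation}\label{eq:equaltime}
\av{f,\tau_0f}^2\leq\|f\|^2\av{f,\chi f}.
\end{equation}
Let $R=\lim_{t\to\infty}e^{\Delta t}\tau_t$. This matrix has non-negative entries, and $\av{f,Rf}=\mu_f(\{\Delta\})$.

\begin{lemma}\label{lem:spectral}
On every finite graph we have $\|R\|\geq1$,
\[
\frac{2\|R\|}\Delta\leq\lambda\leq\frac4{\Delta^2},\qquad\text{and}\qquad\Bub\leq2\ell\sqrt\lambda .
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:spectral}]
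Write a real normalized first excited state as $F\psi$, and let $\Sigma=\sum_x\sigma_x$. For large $a$, both $a\Sigma+F$ and $a\Sigma-F$ are increasing functions of mean zero. Apply the FKG inequality to the first at time $0$ and the second at time $t$. The cross terms cancel by reversibility, leaving $e^{-\Delta t}\leq a^2\sum_{x,y}\tau_t(x,y)$. Thus $R\neq0$. Since $R\leq R^2$ by \eqref{eq:basic}, it follows that $\|R\|\geq1$. Both bounds on $\lambda$ now follow from \eqref{eq:sumrule}.

Let $\hat\tau_\omega=\int e^{i\omega t}\tau_t\,dt$. We have $\av{f,\hat\tau_\omega f}=\int2E(E^2+\omega^2)^{-1}d\mu_f(E)$, so $\hat\tau_\omega$ is positive semidefinite, has diagonal entries at most $\ell$, and has norm at most $\min\{\lambda,4/\omega^2\}$. Plancherel's theorem gives
\[
\sum_y\int\tau_t(x,y)^2dt=\frac1{2\pi}\int\hat\tau_\omega^2(x,x)\,d\omega
\leq\frac\ell{2\pi}\int\min\Bigl\{\lambda,\frac4{\omega^2}\Bigr\}d\omega=\frac4\pi\ell\sqrt\lambda.\qedhere
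\]
\end{proof}

In particular $\Delta_\Lambda$ is the exponential decay rate of $\sum_{x,y}\tau_t(x,y)$, and so decreases in both $\Lambda$ and $J$.

\begin{lemma}\label{lem:AG}
Let $\Lambda$ be as in Theorem~\ref{thm:local}. Then $1/\lambda$ is a $D$-Lipschitz function of $J\in[0,\infty)$, and $\partial_J(J\lambda)\geq c(J\lambda)^2/\Bub$. In particular, for $J<J'$,
\begin{equation}\label{eq:AGint}
\frac1{\lambda(J)}\geq c\int_J^{J'}\frac{ds}{\Bub(s)}.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:AG}]
For $J>0$ the eigenvalue $\lambda$ is simple, with a positive unit eigenvector $f$. By \eqref{eq:Leb} we have $0\leq\partial_J\lambda\leq\av{f,\chi A\chi f}\leq D\lambda^2$, which is the first claim.

For the second, multiply \eqref{eq:AGc} by $\delta$ and sum over all space bonds $\{z,w\}$. For each $v$, the limit of $\delta\sum_{\{z,w\}}\av{vz}\av{vw}$ is at most $D\Bub/2$. Using \eqref{eq:bonds} and integrating over the time coordinate of $y$, we obtain
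\[
\chi A\chi\leq\partial_J\chi+D\Bub\,(\chi+J\partial_J\chi-2h\partial_h\chi).
\]
As $\chi$ is homogeneous of degree $-1$ in $(J,h)$, we have $-h\partial_h\chi=\partial_J(J\chi)$. Also $\Bub\geq1/2$ by \eqref{eq:basic}. Hence $\chi A\chi\leq C\Bub\,\partial_J(J\chi)$, and pairing with $f$ gives $\lambda^2\av{f,Af}\leq C\Bub\,\partial_J(J\lambda)$. If $x\sim y$ then $\chi(y,\cdot)\geq c_0\chi(x,\cdot)$ by Griffiths' inequality, so that $f(y)\geq c_0f(x)$. Thus $\av{f,Af}\geq c_0$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
The first inequality is part of Lemma~\ref{lem:spectral}. By Lemmas~\ref{lem:spectral} and~\ref{lem:AG}, the function $y(s)=s\lambda(s)$ satisfies $y'\geq cy^{3/2}/\ell(J+\eps)$ on $[J,J+\eps]$. Integrating gives $y(J)^{-1/2}\geq c\eps/\ell(J+\eps)$.
\end{proof}

\subsection{Adding and removing small fields}
On the transitive graph $G$, write $\lambda_n=\lambda_{B_n}$ and $\lambda_\infty=\sup_n\lambda_n$, and define
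\[
J_u:=\sup\{J:\lambda_\infty(J)<\infty\}.
\]
The function $1/\lambda_\infty$ is $D$-Lipschitz and equals $1$ at $J=0$. Moreover, $G$ contains arbitrarily long paths, whose gaps at $J=1$ tend to zero \cite{Pf}. It follows that
\begin{equation}\label{eq:Ju}
1/D\leq J_u\leq1,\qquad\lambda_\infty(J_u)=\infty,\qquad 1/\lambda_\infty(J)\leq D(J_u-J)\quad(J\leq J_u).
\end{equation}
The next lemma turns a large norm into order. We allow the radii to vary along the path, since this will be needed near the boundary of the Cayley tree.

\begin{lemma}\label{lem:path}
There is $c_1=c_1(D)>0$ such that the following hold whenever $1/(2D)\leq J<J+3\eps\leq2$.
\begin{enumerate}
\item If $n\geq1$ and $\Lambda\supseteq B(v,2n)$, then a field of size $C\eps^{-1}\lambda_n(J)^{-1/2}$ at $v$ gives $\av{Z_v}_\Lambda\geq\sqrt\eps/7$ at coupling $J+2\eps$.
\item Let $v_0,\dots,v_k$ be a simple path and let $n_0,\dots,n_k\geq1$ satisfy $\sum_i\lambda_{n_i}(J)^{-1/2}\leq c_1\eps^4$. If $\Lambda$ contains every ball $B(v_i,2n_i)$, then $\av{Z_{v_0}Z_{v_k}}_\Lambda\geq\eps/98$ at coupling $J+3\eps$ and zero field.
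\end{enumerate}
\end{lemma}

We first deduce Theorem~\ref{thm:sharp}.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
All the claims about $\Delta$ follow from Lemma~\ref{lem:spectral} and \eqref{eq:Ju}. Since $\lambda_n(J_u)\to\infty$, Lemma~\ref{lem:path}(2) applies at $J=J_u$ to any fixed path once the radii are large enough. This gives $q(J_u+3\eps)\geq\eps/98$ for $0<\eps\leq1/3$, and $q$ is increasing.

Let $k_n=\min_{x\in B_n}\tau^G_0(o,x)$. If $J<J_u$ then $|B_n|k_n^2\leq\|\tau_0^G\|^2\leq\lambda_\infty<\infty$ by \eqref{eq:equaltime}, so $q(J)=0$. For the last claim we argue as in \cite{Sch,H16}. Griffiths' inequality gives $k_{n+n'}\geq k_nk_{n'}$, so that $k_n\leq\gamma^{-n/2}$ for all $J<J_u$, where $\gamma=\lim|B_n|^{1/n}$. Each $\tau_0^G(o,x)$ is a supremum of continuous increasing functions of $J$, and is therefore left-continuous. The same bound thus holds at $J_u$, and $q(J_u)=0$ if $\gamma>1$.
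\end{proof}

The proof of Lemma~\ref{lem:path} has two ingredients. The first produces magnetization from a small field at one vertex.

\begin{lemma}\label{lem:add}
Let $\Lambda$ be finite, $0<J_0\leq2$, and $0<\eps\leq1$. There is a vertex $x$ such that a field of size $1/\ell(J_0)$ at $x$ gives $\av{Z_x}\geq\sqrt\eps/7$ at coupling $J_0+\eps$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:add}]
Let $H'\geq0$ be the zero-field Hamiltonian minus its ground state energy. For $\eta>0$ let $\phi_x$ be the ground state of $H'-\eta Z_x$, and put $M_x=\av{\phi_x,Z_x\phi_x}$ and $M=\max_xM_x$. Using $\psi$ as a trial state shows that $\av{\phi_x,H'\phi_x}\leq\eta M_x$. The ground state energy of $H'-\eta Z_v$ is at least $-\eta M_v$, so using $\phi_x$ as a trial state for this operator gives
\begin{equation}\label{eq:2M}
\av{\phi_x,Z_v\phi_x}\leq M_x+M_v\leq2M\qquad\text{for all }v.
\end{equation}

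Represent the field at $x$ by bonds to a ghost vertex, and apply \eqref{eq:AGc} with one vertex equal to $(x,0)$ and the other three equal to the ghost. In the final sum, the ghost bonds contribute at most $(1+M_x^2)\eta\partial_\eta M_x$, and the other bonds are controlled by \eqref{eq:bonds} and \eqref{eq:2M}. The result is
\[
M_x\leq M_x^3+(1+M_x^2)\eta\partial_\eta M_x+8M^2(J\partial_J-2h\partial_h)M_x .
\]
We have $-h\partial_hM_x=(J\partial_J+\eta\partial_\eta)M_x$ by homogeneity, and $\eta\partial_\eta M_x\leq M_x$ by the GHS inequality. Hence $M_x\leq\eta\partial_\eta M_x+24M^2\partial_J(JM_x)$. In terms of $Q_x=JM_x/\eta$, this says that
\[
(\eta\partial_\eta+24M^2J\partial_J)Q_x\geq0 .
\]

Each $Q_x$ extends analytically to $\eta=0$, where it equals $J\chi(x,x)$. Let $Q=\max_xQ_x=JM/\eta$, and let $J(\eta)$ solve
\[
J'=24M^2J/\eta=24\eta Q^2/J,\qquad J(0)=J_0 .
\]
Along this curve every $Q_x$ is non-decreasing, and hence so is $Q$. Consequently
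\[
J^2-J_0^2=\int_0^\eta48sQ^2\,ds\leq24J^2M^2\qquad\text{and}\qquad \eta J_0\ell(J_0)\leq JM .
\]
For as long as $M\leq\sqrt\eps/7$, the first bound gives $J\leq J_0(1-\eps/2)^{-1/2}\leq J_0(1+\eps/2)\leq J_0+\eps$, and the second then gives $\eta\leq1/\ell(J_0)$. Thus $M$ reaches $\sqrt\eps/7$ at a point satisfying these two bounds. The claim follows by monotonicity in $J$ and $\eta$.
\end{proof}

The second ingredient removes fields of small total size. The loss does not depend on the length of the path.

\begin{lemma}\label{lem:remove}
Let $v_0,\dots,v_k$ be a simple path in $\Lambda$. Suppose that $\av{Z_{v_i}}\geq\theta>0$ for every $i$, at coupling $J$ and with fields satisfying $\sum_x\eta_x\leq\eps\theta^4/2$. Then $\av{Z_{v_0}Z_{v_k}}\geq\theta^2/2$ at coupling $J+\eps$ and zero field.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:remove}]
Write $P(x,y)$ and $P'(x,y)$ for $\av{Z_xZ_y}$ with and without the fields. At every coupling, the fields lower the ground state energy by an amount in $[0,\sum_x\eta_x]$. The derivative of this amount in the coupling is the sum of $P-P'\geq0$ over all edges. We may therefore fix a coupling in $[J,J+\eps]$ at which this sum is at most $\theta^4/2$.

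At this coupling $P(v_0,v_i)\geq\theta^2$ for all $i$. Apply \eqref{eq:L77} with $F=Z_{v_i}Z_{v_{i+1}}$ and $F'=Z_{v_0}Z_{v_i}$, and divide by $P(v_0,v_i)P(v_0,v_{i+1})$, to get
\[
\left|\frac{P'(v_0,v_{i+1})}{P(v_0,v_{i+1})}-\frac{P'(v_0,v_i)}{P(v_0,v_i)}\right|
\leq\theta^{-4}(P-P')(v_i,v_{i+1}).
\]
The ratio equals $1$ at $i=0$, so it is at least $1/2$ at $i=k$. Increasing the coupling to $J+\eps$ can only increase $P'$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:path}]
Theorem~\ref{thm:local} gives $\ell_{B_n}(J+\eps)\geq c\eps\lambda_n(J)^{1/2}$. Let $x\in B_n$ be the vertex provided by Lemma~\ref{lem:add} with $J_0=J+\eps$. An automorphism taking $x$ to $v$ maps $B_n$ into $B(v,2n)$, so (1) follows from Griffiths' inequalities. For (2), apply the fields from (1) at all the $v_i$ simultaneously. Their total size is at most $Cc_1\eps^3$, so Lemma~\ref{lem:remove} applies with $\theta=\sqrt\eps/7$ if $c_1$ is small enough.
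\end{proof}

\subsection{Decay along geodesics}
From now on $G=T$, and $|x|=d(o,x)$. Fix a bi-infinite geodesic $(x_i)_{i\in\mathbb Z}$, and for $1\leq L\leq\infty$ let $W_L$ be its $L$-neighbourhood. By Griffiths' inequality and Fekete's lemma we may define $r_L$ and $\kappa_L$ by
\[
r_L=b^{-1/2}e^{-\kappa_L}:=\lim_{d\to\infty}\tau_0^{W_L}(x_0,x_d)^{1/d}=\sup_{d\geq1}\tau_0^{W_L}(x_0,x_d)^{1/d}\in[c_0,1].
\]
The rate $r_L$ increases with $L$ and $J$, and is left-continuous in $J$. We write $\kappa=\kappa_\infty$. These rates control the susceptibility matrix up to constant factors.

\begin{lemma}\label{lem:rate}
Let $d(x,y)=d$. Then $\chi_{B(x,L+d)}(x,y)\geq r_L^{d+1}/(2J)$. If $d\leq L$ and $r_L<1$, then
\[
\chi_{B(x,L)}(x,y)\leq\frac{r_L^d}{2J(1-r_L)} .
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:rate}]
We may take $x=x_0$ and $y=x_d$, and we work in $W_L$. Let $S\subseteq B(x,L+d)$ consist of the vertices whose nearest point on the geodesic is one of $x_{-d},\dots,x_d$. Only two edges leave $S$. By \eqref{eq:SL} and \eqref{eq:basic}, the function $F(i)=\sup_{j\geq i}\tau_0(x_0,x_j)$ satisfies $F(i+d+1)\leq2J\chi_S(x,y)F(i)$ for $i\geq0$. Iterating gives the lower bound.

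For the upper bound, fix $\beta>0$, let $Y_i=\int_0^\beta\sigma_{x_i}(t)\,dt$, and put
\[
u(i)=\beta^{-1}\av{Y_0Y_i}=\int(1-|t|/\beta)_+\tau_t(x_0,x_i)\,dt.
\]
By \eqref{eq:basic} we have $u(i)^{1/i}\to r_L$. The graph $W_L$ has a reflection fixing $x_0$ and its side branches, and a reflection in the edge $\{x_0,x_1\}$. Reflection positivity, applied along symmetric exhaustions, shows that $(u(i+j))_{i,j\geq0}$ and $(u(i+j+1))_{i,j\geq0}$ are positive semidefinite. So $u$ is log-convex, the ratios $u(i+1)/u(i)$ increase to $r_L$, and $u(i)\leq r_L^iu(0)$.

We bound $u(0)$ by Gaussian domination \cite{FSS} across the single edge $\{x_0,x_1\}$. In a symmetric finite approximation, deleting this edge leaves two independent, identically distributed halves. With $\mathbb E$ their joint law, the function
\[
g\longmapsto\mathbb E\exp\Bigl[-\frac J2\int(\sigma_{x_0}(t)-\sigma_{x_1}(t)-g(t))^2dt\Bigr]
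\]
has non-negative Fourier transform, and so is largest at $g=0$. Expanding to second order in the direction $\one_{[0,\beta]}$ gives $\av{(Y_0-Y_1)^2}\leq\beta/J$. Hence $(1-r_L)u(0)\leq u(0)-u(1)\leq1/(2J)$. We conclude by letting $\beta\to\infty$, since $B(x,L)\subseteq W_L$.
\end{proof}

We pass from entries to norms with the following standard computation.

\begin{lemma}\label{lem:norm}
Let $Q$ be a symmetric matrix with non-negative entries, indexed by a subset of $T$, and let $a_0,a_1,\dots\geq0$. Write $d=d(x,y)$.
\begin{enumerate}
\item If $Q(x,y)\leq a_db^{-d/2}$ for all $x,y$, then $\|Q\|\leq\sum_d(d+1)a_d$.
\item If $Q$ is indexed by $B_{3k}$, with $k\geq1$, and $Q(x,y)\geq a_db^{-d/2}$ whenever $d\leq k$, then $\|Q\|\geq\frac16\sum_{d\leq k}(d+1)a_d$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:norm}]
For (1), fix an end of $T$, and let $f>0$ be a function that is multiplied by $\sqrt b$ at each step towards it. At most $b^{d-j}$ vertices are reached from $x$ by a geodesic that makes $j$ steps towards the end and then $d-j$ steps away, and at these vertices $f$ equals $b^{j-d/2}f(x)$. Thus $Qf\leq\sum_d(d+1)a_df$, and Schur's test applies.

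For (2), take $f(x)=b^{-|x|/2}$ and count steps towards $o$ instead. If $k\leq|x|\leq2k$ and $j\leq d\leq k$, there are at least $\frac12b^{d-j}$ such vertices in $B_{3k}$. So $Qf(x)\geq\frac12\sum_{d\leq k}(d+1)a_df(x)$ for these $x$, which carry at least a third of $\|f\|^2$.
\end{proof}

Combining the lower bounds in these two lemmas gives
\begin{equation}\label{eq:lamlower}
\lambda_{4k+L}\geq c\sum_{d=0}^k(d+1)e^{-\kappa_Ld}\qquad(k\geq1,\ 1\leq L\leq\infty).
\end{equation}
Together with the upper bounds, this shows that $\lambda_\infty<\infty$ if and only if $\kappa>0$. By \eqref{eq:Ju} and left-continuity, $\kappa(J_u)=0$. For $J\leq J_u$ we therefore have
\begin{equation}\label{eq:twosided}
cb^{-d/2}e^{-\kappa d}\leq\chi_T(x,y)\leq Cb^{-d/2}e^{-\kappa d}\qquad\text{and}\qquad\lambda_\infty\geq c\kappa^{-2},
\end{equation}
where $d=d(x,y)$.

\begin{lemma}\label{lem:critball}
For $n\geq2$ we have $cn^2/\log^2n\leq\lambda_n(J_u)\leq Cn^2$.
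\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:critball}]
The upper bound follows from \eqref{eq:twosided} and Lemma~\ref{lem:norm}. For the lower bound, let $L\geq2$, $|z|=L$, and $|y|=L+1$. Integrating \eqref{eq:SL} with $S=B_L$ and using \eqref{eq:twosided} gives
\[
cb^{-L/2}\leq\chi_T(o,y)\leq J\chi_{B_L}(o,z)\sum_{|w|=L+1}\chi_T(w,y)\leq CL\,\chi_{B_L}(o,z),
\]
since at most $b^j$ of the vertices $w$ lie at distance $2j$ from $y$. By Lemma~\ref{lem:rate} the right side is at most $CLb^{-L/2}e^{-\kappa_LL}$. Hence $\kappa_L(J_u)\leq C(\log L)/L$. For $n\geq10$, apply \eqref{eq:lamlower} with $k=L=\lfloor n/5\rfloor$. For smaller $n$, use $\lambda_n\geq1$.
\end{proof}

We next show that the bubble diagram diverges at most logarithmically. It is important that the first bound below can be used at couplings above $J_u$.

\begin{lemma}\label{lem:bubble}
Let $n\geq1$. If $\kappa_{16n}(J)\geq-1/(16n)$ then $\Bub_{B_n}(J)\leq C\log(2+n)$. If $J<J_u$ then $\Bub_{B_n}(J)\leq C\log(2+\lambda_\infty(J))$.
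\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:bubble}]
Let $L=16n$. In both cases $r_L\leq2^{-1/2}e^{1/16}<1$, so Lemma~\ref{lem:rate} gives
\begin{equation}\label{eq:8n}
\chi_{B_{8n}}(x,y)\leq Cb^{-d/2}e^{-\kappa_Ld}\leq Cb^{-d/2},\qquad d=d(x,y).
\end{equation}
For $d\leq2n$, let $a_d$ be $b^{d/2}$ times the largest value of $\tau_0^{B_n}$ on a pair at distance $d$. Any pair in $B_{6n}$ at distance $d$ is the image of a maximizing pair under an automorphism, and this automorphism maps $B_n$ into $B_{8n}$. So $\tau_0^{B_{8n}}\geq a_db^{-d/2}$ on all such pairs.

Let $1\leq k\leq2n$. By \eqref{eq:8n} and Lemma~\ref{lem:norm}(1), the restriction of $\chi_{B_{8n}}$ to $B_{3k}$ has norm at most $Ck^2$. By \eqref{eq:equaltime}, the restriction of $\tau_0^{B_{8n}}$ has norm at most $Ck$. Lemma~\ref{lem:norm}(2) now gives $\sum_{d\leq k}(d+1)a_d\leq Ck$, so the sum of $a_d$ over any dyadic interval is at most $C$. Finally, by \eqref{eq:basic} and \eqref{eq:8n},
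\[
\Bub_{B_n}\leq\max_x\sum_y\tau_0^{B_n}(x,y)\chi_{B_n}(x,y)\leq C\sum_{d=0}^{2n}a_de^{-\kappa_Ld}.
\]
This is at most $C\log(2+n)$. When $J<J_u$ we have $\kappa_L\geq\kappa>0$, so it is also at most $C\log(2+1/\kappa)$, and we conclude by \eqref{eq:twosided}.
\end{proof}

\subsection{The ordered phase}
We now estimate the distance from the leaves at which Lemma~\ref{lem:path} starts to apply.

\begin{lemma}\label{lem:depth}
For all sufficiently small $\eps>0$, there is an integer $2\leq j_0\leq C\eps^{-1/2}\log^{5/2}(1/\eps)$ such that
\[
\sum_{j\geq j_0}\lambda_{\lfloor j/2\rfloor}(J_u+\eps)^{-1/2}\leq c_1\eps^4 .
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:depth}]
Let $n=\lceil C_1\eps^{-1/2}\log^{3/2}(1/\eps)\rceil$ and $L=16n$. Suppose that $\kappa_L(J_u+\eps)\geq-1/L$. Then $\Bub_{B_n}\leq C\log n$ on $[J_u,J_u+\eps]$ by Lemma~\ref{lem:bubble}, so Lemma~\ref{lem:critball} and \eqref{eq:AGint} give
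\[
cn^2/\log^2n\leq\lambda_n(J_u)\leq C\eps^{-1}\log n .
\]
This is false if $C_1$ is a large constant and $\eps$ is small. Hence $\kappa_L(J_u+\eps)<-1/L$. By \eqref{eq:lamlower}, $\lambda_i(J_u+\eps)\geq ce^{i/(4L)}$ for every $i\geq1$. The sum in question is therefore at most $CLe^{-j_0/(16L)}$. Since $L\leq1/\eps$, we can take $j_0=\lceil100L\log(1/\eps)\rceil$.
\end{proof}

We also need a way to amplify a small magnetization. Let $T_n\subseteq T$ denote the rooted tree with generations $0,\dots,n$ in which every vertex before generation $n$ has $b$ children. A \textbf{$\mu$-source} is a finite subtree of $T_\infty$ containing the root, equipped with non-negative fields, whose root has magnetization at least $\mu$ when the subtree is considered by itself.

\begin{lemma}\label{lem:amplify}
There exist $J_0<J_u$, $k\geq1$, and $\theta>0$ with the following property. For every $\mu>0$ there is $j(\mu)$ such that, if $J\geq J_0$ and $j\geq j(\mu)$ and each leaf of $T_{jk}$ is made the root of a $\mu$-source, then the root of the resulting tree has magnetization at least $\theta$.
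\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:amplify}]
We have $r_\infty(J_u)=b^{-1/2}>1/b$. By left-continuity there are $J_0\in(1/(2D),J_u)$ and finite $d,L$ such that $\tau_0^{B(x,L)}(x,y)>b^{-d}$ at coupling $J_0$ when $d(x,y)=d$. Multiply such bounds along a path from the root to a leaf of $T_{k-1}$, using the bound $c_0$ on a bounded number of edges at either end. This shows that $b^k$ times the root-to-leaf correlation in $T_{k-1}$ tends to infinity with $k$.

We use the space-time random-cluster representation \cite{AKN,BjT}. Its configurations consist of cuts on the time lines, bridges between neighbouring lines, and marks representing the fields. The magnetization at $x$ is the probability that $(x,0)$ is connected to a mark, and at zero field $\tau_0$ is a connection probability. The measure is positively associated and increasing in $J$, and the cuts are dominated by a Poisson process of rate $2$. If the graph is partitioned into subgraphs, the measure dominates independent copies of the measures on these subgraphs, together with independent Poisson bridges of rate $J$ on the remaining edges.

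Sample the zero-field model on $T_{k-1}$ at coupling $J_0$, and add Poisson bridges of rate $J_0$ from its leaves to generation $k$. Let $Y$ be the number of vertices in generation $k$ that receive a bridge from the cluster of the root at time $0$. By positive association, $\mathbb EY$ is at least $e^{-2}(1-e^{-J_0})b^k$ times the root-to-leaf correlation. Fix $k$ with $\mathbb EY>1$.

Suppose that the subtrees rooted in generation $k$ are $s$-sources. By domination and stationarity in time, the whole tree is then a $\Phi(s)$-source, where $\Phi(s)=1-\mathbb E(1-s)^Y$. From any $\mu\in(0,1]$, the iterates of $\Phi$ converge to the survival probability of the Galton--Watson process with offspring $Y$. We take $\theta$ to be half of this positive number.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:jump}]
Let $J\geq J_0$ and $\eta>0$. With field $\eta$ on their leaves, the trees $T_0,\dots,T_{k-1}$ are $\mu$-sources for some $\mu>0$. Since $T_n\subseteq B_n$, Lemma~\ref{lem:amplify} gives
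\begin{equation}\label{eq:centre}
\liminf_{n\to\infty}\av{Z_o}_{n,\eta}\geq\theta .
\end{equation}
Thus $J_c\leq J_0<J_u$. We know from Theorem~\ref{thm:sharp} that $q(J_u)=0$.

Let $\eps$ be small, work at coupling $J_u+4\eps$, and let $v_0,v_1,\dots$ be a ray from the root of $T_\infty$. We have $B(v_i,i)\subseteq T_{2j}$ for $i\leq j$. By Lemmas~\ref{lem:depth} and~\ref{lem:path}(2), it follows that $\av{Z_{v_{j_0}}Z_{v_j}}_{T_{2j}}\geq\eps/98$ for every $j\geq j_0$. By Lemma~\ref{lem:path}(1), a field at $v_j$ whose size tends to zero as $j\to\infty$ gives $v_j$ magnetization at least $\sqrt\eps/7$. Griffiths' inequality then shows that there are $\mu$-sources of arbitrarily small total field, with the fixed value $\mu=c_0^{j_0}\eps^{3/2}/686$.

By Lemma~\ref{lem:amplify}, any vertex of $T$ can therefore be given magnetization at least $\theta$ in a finite subtree, using fields of arbitrarily small total size. Do this simultaneously for all vertices of a given path and apply Lemma~\ref{lem:remove}. We obtain $q(J_u+5\eps)\geq\theta^2/2$, and $\theta$ does not depend on $\eps$.
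\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:essential}]
We begin with the lower bounds, at coupling $J_u+4\eps$. A vertex $v$ with $|v|=n-j$ satisfies $B(v,j)\subseteq B_n$. Lemmas~\ref{lem:depth} and~\ref{lem:path}(2) therefore give $\av{Z_oZ_x}_{B_n}\geq\eps/98$ whenever $|x|\leq n-j_0$. For $n>j_0$, Griffiths' inequality yields
\[
\av{Z_oZ_x}_{B_n}\geq c_0^{j_0}\eps/98\qquad\text{for every }x\in B_n .
\]
Averaging over $x$ and using Cauchy--Schwarz gives the same lower bound on $m$. For $m_\partial$, use $\av{Z_{z_n}}_{n,\eta}\geq\av{Z_{z_n}Z_o}_{B_n}\av{Z_o}_{n,\eta}$ and \eqref{eq:centre}. Both estimates hold with $\liminf$, and the bound on $j_0$ gives the claim.

For the upper bounds, work at $J=J_u+\eps$ and let $i=\lfloor c_2\eps^{-1/2}\rfloor$. If $c_2$ is small, Lemma~\ref{lem:critball} and the Lipschitz bound in Lemma~\ref{lem:AG} give $\lambda_i(J)\leq Ci^2$. (A similar shift of the critical window under free boundary conditions was proven on $\mathbb Z^d$ in \cite{CJN}.) Fix all spins with $|x|<n-i$ to be $+1$ at all times, which can only increase correlations. The rest of $B_n$ splits into independent copies of $T_i$, each with field $J$ at its root $\rho$.

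When there is no field at the leaves, the GHS inequality bounds the magnetization at a vertex $x$ of such a copy by $J\chi_{T_i}(\rho,x)$. Since $\|\chi_{T_i}\one_\rho\|\leq\lambda_i$, the average of this bound, either over the leaves or over all of $T_i$, is at most $Ci^2b^{-i/2}$. The tree $T_i$ does not depend on $n$, so letting $\eta\downarrow0$ gives $m_\partial\leq Ci^2b^{-i/2}$. The fixed spins make up a proportion at most $b^{-i}$ of $B_n$, and the proportion of pairs lying in a common copy tends to zero. Hence $m\leq b^{-i}+Ci^2b^{-i/2}$. These are the required bounds, and monotonicity in $J$ shows that both magnetizations vanish on $[0,J_u]$.
\end{proof}

\subsection{Reflection in time}
It remains to prove Theorem~\ref{thm:gap}. Lemma~\ref{lem:spectral} places the gap between $2/\lambda$ and $2/\sqrt\lambda$, and we must show that the upper bound is nearly attained. Define
\[
N=\int_{\mathbb R}|t|\,\tau_t\,dt\qquad\text{and}\qquad I=\max_xN(x,x).
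\]

\begin{lemma}\label{lem:gap}
On every finite graph with degrees at most $D$ we have $\lambda\Delta^2I\geq c$.
\end{lemma}

We postpone the proof of this lemma and first complete the proof of the theorem.

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
The upper bounds follow from Theorem~\ref{thm:sharp} and Lemmas~\ref{lem:spectral} and~\ref{lem:critball}.

Let $y(s)=\int_0^sdu/\log(2+\lambda_\infty(J_u-u))$. By \eqref{eq:AGint} and Lemma~\ref{lem:bubble} we have $\lambda_\infty(J_u-s)\leq C/y(s)$, so that $y'\geq c/\log(2+1/y)$. Integrating gives $y\log(2+1/y)\geq cs$, and hence
\begin{equation}\label{eq:gamma}
\lambda_\infty(J_u-s)\leq Cs^{-1}\log(e/s).
\end{equation}

Now work on $B_n$ with $J\leq J_u$, and let $\xi=1+\min\{n,1/\kappa\}$. By \eqref{eq:twosided} and Lemma~\ref{lem:norm}, we have $\lambda\leq C\xi^2$ and $\|\chi\one_x\|^2\leq C\xi$ for every $x$. Since $\av{f,Nf}=\int2E^{-2}d\mu_f(E)$, the matrix $N$ is positive semidefinite with norm at most $\lambda/\Delta$. Thus $\|N\one_x\|^2\leq I\lambda/\Delta\leq C(I\lambda)^{3/2}$ by Lemma~\ref{lem:gap}. From \eqref{eq:Leb} and $|t|\leq|s|+|t-s|$ we get $\partial_JN\leq NA\chi+\chi AN$. It follows that for almost every $J$,
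\[
\partial_JI\leq2D\max_x\|N\one_x\|\,\|\chi\one_x\|\leq C(I\lambda)^{3/4}\xi^{1/2}\leq CI^{3/4}\xi^2 .
\]
At $J=1/(2D)$ we have $\lambda\leq2$, and hence $\Delta\geq1$ and $I\leq2$. Integrating from this point, and using \eqref{eq:twosided} and \eqref{eq:gamma} to bound $\xi$, gives
\[
I(J_u-\eps)^{1/4}\leq C+C\int_\eps^1\min\bigl\{n^2,s^{-1}\log(e/s)\bigr\}\,ds\qquad(0\leq\eps\leq1/(2D)).
\]
So $I(J_u-\eps)\leq C\log^8(1/\eps)$ uniformly in $n$, and $I(J_u)\leq C\log^8n$. The lower bounds follow from $\Delta\geq c(\lambda I)^{-1/2}$ together with \eqref{eq:gamma} and Lemma~\ref{lem:critball}.
\end{proof}

To prove Lemma~\ref{lem:gap} we follow \cite{DCP} in applying the Simon--Lieb inequality to a random set built from a reflection. The expansion below is equivalent to the folded random currents of \cite{ADTW}. We need an additional factor $\cosh^{-2}K_{vw}$, without which the time bonds would make an infinite contribution as $\delta\downarrow0$.

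\begin{lemma}\label{lem:reflect}
Consider a zero-field ferromagnet on a finite set $V_+\sqcup P\sqcup V_-$, with no bonds between $V_+$ and $V_-$. Suppose that it is invariant under an involution $v\mapsto\bar v$ that exchanges $V_+$ with $V_-$ and fixes $P$ pointwise. Then for $x\in V_+$ and $z\in V_-$,
\[
(1-\av{x\bar x})\av{xz}\leq\sum_{v\in V_+}\ \sum_{w\in V_+\cup P}\bigl(\av{xv}-\av{x\bar v}\bigr)\tanh(K_{vw})\,\alpha_{vw}\av{wz},
\]
where $\alpha_{vw}=1$ for $w\in P$, and $\alpha_{vw}=\dfrac{\av{w\bar w}}{(1-\av{w\bar w})\cosh^2K_{vw}}$ for $w\in V_+$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:reflect}]
Use the variables $\sigma_v$ and $\zeta_v=\sigma_v\sigma_{\bar v}$ for $v\in V_+\cup P$, so that $\zeta=1$ on $P$. For a bond $e=\{u,v\}$ write $\sigma_e=\sigma_u\sigma_v$. If $e$ meets $V_+$, then $e$ and its mirror image have joint weight $1+\one(\zeta_u=\zeta_v)(e^{2K_e\sigma_e}-1)$. Expand the product of these weights over sets $\omega$ of bonds meeting $V_+$, and sum over $\zeta$. For a product $F$ of spins in $V_+$, this gives $\av F=\sum_\omega\nu_F(\omega)$, where
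\[
\nu_F(\omega)=\frac{2^{k(\omega)}}{\mathcal Z}\sum_\sigma F(\sigma)\prod_{e\subseteq P}e^{K_e\sigma_e}\prod_{e\in\omega}\bigl(2\sinh^2K_e+\sigma_e\sinh2K_e\bigr).
\]
Here $\mathcal Z$ is the partition function and $k(\omega)$ counts the clusters of $\omega$ that avoid $P$. All coefficients are non-negative, so $\nu_F$ is a non-negative measure. Let $\cS$ be the union of the clusters avoiding $P$. Inserting $1-\zeta_v$ before summing over $\zeta$ gives $\nu_F(v\in\cS)=\av{F(1-\zeta_v)}$. Writing $\nu_{xv}$ for $\nu_{\sigma_x\sigma_v}$, we have in particular
\begin{equation}\label{eq:fold}
\nu_1(w\notin\cS)=\av{w\bar w}\qquad\text{and}\qquad\nu_{xv}(v\in\cS)=\av{xv}-\av{x\bar v}.
\end{equation}

The event $\cS=S$ excludes the bonds leaving $S$ and puts no condition on the bonds inside $S$. Summing over the latter restores two independent copies of the model on $S$. So $\nu_{xv}(\cS=S)=\nu_1(\cS=S)\av{xv}_S$ for $x,v\in S$. Multiplying \eqref{eq:SLc} by $\nu_1(\cS=S)$ and summing over $S\ni x$, we obtain
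\[
(1-\av{x\bar x})\av{xz}\leq\sum_{v,w}\tanh(K_{vw})\,\nu_{xv}(v\in\cS,\ w\notin\cS)\av{wz}.
\]
It remains to show that $\nu_{xv}(v\in\cS,w\notin\cS)\leq\alpha_{vw}\nu_{xv}(v\in\cS)$ when $w\in V_+$.

Let $\mathcal E$ be the event that $v$ and $w$ lie in distinct clusters that both avoid $P$. Condition on the cluster $U$ of $v$, supposing that it avoids $P$ and $w$. It has weight zero unless $x\in U$. If $x\in U$, the remaining bonds are distributed according to $\nu_1$ for the model with $U\cup\bar U$ deleted. By \eqref{eq:fold} and Griffiths' inequality, $w$ is then connected to $P$ with probability at most $\av{w\bar w}$. Hence
\[
\nu_{xv}(v\in\cS,\ w\notin\cS)\leq\frac{\av{w\bar w}}{1-\av{w\bar w}}\,\nu_{xv}(\mathcal E).
\]
Adding the bond $\{v,w\}$ maps $\mathcal E$ injectively into $\{v\in\cS\}\setminus\mathcal E$. It reduces $k(\omega)$ by one, and so multiplies the weight by at least $\sinh^2K_{vw}$. Thus $\cosh^2(K_{vw})\,\nu_{xv}(\mathcal E)\leq\nu_{xv}(v\in\cS)$, which completes the proof.
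\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:gap}]
Let $\Gamma_t$ be the diagonal matrix with entries $\tau_{2t}(w,w)/(1-\tau_{2t}(w,w))$. Apply Lemma~\ref{lem:reflect} to the discrete-time model, reflected in time $0$, with the two points $(x,u)$ and $(z,-s)$ for $u,s>0$. As $\delta\downarrow0$, the factor $\tanh K_{vw}/\cosh^2K_{vw}$ is asymptotic to $J\delta$ on a space bond and to $4\delta$ on each of the two time bonds at a vertex. The terms with $w\in P$ are $O(\delta)$. Near $t=0$ we have $\tau_{u-t}-\tau_{u+t}=O(t)$ and $\Gamma_t=O(1/t)$, uniformly in $\delta$ for the fixed graph, and the summands decay exponentially as $t\to\infty$. The sums therefore converge, giving
\[
(1-\tau_{2u}(x,x))\,\tau_{u+s}(x,z)\leq\int_0^\infty\bigl[(\tau_{u-t}-\tau_{u+t})(8+JA)\Gamma_t\,\tau_{t+s}\bigr](x,z)\,dt .
\]
Multiply by $e^{\Delta(u+s)}$ and let $s\to\infty$ and then $u\to\infty$. The entries of $\tau_t$ are at most $e^{-\Delta|t|}$, and $e^{\Delta u}(\tau_{u-t}-\tau_{u+t})=O(t)$ for $t\leq1$ uniformly in $u\geq2$. Dominated convergence thus yields
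\[
R\leq R\,(8+JA)\Bigl[\int_0^\infty(1-e^{-2\Delta t})\Gamma_t\,dt\Bigr]R .
\]
Taking norms and using $R\neq0$, we get
\begin{equation}\label{eq:residue}
1\leq C\|R\|\Delta\max_w\int_0^\infty t\,\Gamma_t(w,w)\,dt .
\end{equation}

The probability measure $\mu=\mu_{\one_w}$ has second moment $\|[H,Z_w]\psi\|^2=4$ and fourth moment $\|[H,[H,Z_w]]\psi\|^2\leq C$. The Paley--Zygmund inequality gives $\mu([1,\infty))\geq c$, so that $1-\tau_{2t}(w,w)\geq c\min\{t,1\}$. The integral in \eqref{eq:residue} is therefore at most $C(1+I)$. This is at most $CI$, since $I\geq1/2$ by \eqref{eq:basic}. Finally $\|R\|\leq\lambda\Delta/2$ by Lemma~\ref{lem:spectral}, and the claim follows.
\end{proof}

\end{document}
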